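\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage[american]{babel}
\usepackage{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\NU}[1]{\mathrm{V}(#1)}
\newcommand{\lara}[1]{\langle{#1}\rangle}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Brauer character values of $p$-singular torsion units]
{Brauer character values of $p$-singular torsion units in integral group rings}
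\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hertweck expressed the Brauer character values of a $p$-regular torsion unit of
an integral group ring in terms of its partial augmentations. Both sides of his
formula can be formed for torsion units of any order. It is shown that the
formula is valid for all units of order $p^{a}m$, where $p\nmid m$, if and only
if $a=0$, $m=1$ or $m$ is a prime. For every other order it holds modulo $p$
but can fail modulo $p^{2}$. Examples are given in solvable groups of the least
possible Fitting length, and in all large symmetric and alternating groups.
The range of validity of the partial augmentations power property of Margolis
and del R\'{\i}o is determined as well.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:intro}

How much do the partial augmentations of a torsion unit say about its
eigenvalues in a modular representation? Let $G$ be a finite group, and let $u$
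be a torsion element of $\NU{\ZZ G}$, the group of units of augmentation one in
$\ZZ G$. The partial augmentation $\eps_{x}(u)$ is the sum of the coefficients
of $u$ over the conjugacy class $x^{G}$. Let $\Theta$ be a representation of $G$
in characteristic $p$. Following Brauer, lift the eigenvalues of $\Theta(u)$ to
complex roots of unity of order prime to $p$, and call their sum $\varphi(u)$.
This requires no assumption on the order of $u$. We have
$\varphi(u)=\varphi(u_{p'})$ for the $p'$-part $u_{p'}$ of $u$, and in particular
the Brauer character $\varphi$ is now defined on all of $G$. The relation to be
studied is
\begin{equation}\label{B}
\varphi(u)=\sum_{x^{G}}\eps_{x}(u)\varphi(x),
\end{equation}
the sum being taken over all conjugacy classes of $G$.

Hertweck \cite[Theorem~3.2]{He07} proved (\ref{B}) for $p$-regular $u$, that is,
when $p$ does not divide the order of $u$. Only $p$-regular classes contribute
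in that case. His theorem made Brauer characters available to the method of
Luthar and Passi \cite{LP89}, now known as the HeLP method. Units of order
divisible by $p$ have since been studied in characteristic $p$ by means of
lattices \cite{BM17,EM22}. The earlier work closest to our question is that of
Margolis and del R\'{\i}o \cite{MR19} on the \emph{power property}
\begin{equation}\label{PAP}
\eps_{y}(u^{d})=\sum_{x^{G}:\;x^{d}\sim y}\eps_{x}(u)
\quad\text{for all $y\in G$,}
\end{equation}
where $\sim$ denotes conjugacy in $G$. They proposed (\ref{PAP}) as a weak form
of the Zassenhaus conjecture, according to which $u$ should be conjugate in
$\QQ G$ (rationally conjugate) to an element of $G$. They proved (\ref{PAP}) for
units which map to $1$ modulo a nilpotent normal subgroup. This covers the
counterexamples to the Zassenhaus conjecture found by Eisele and Margolis
\cite{EM18}. A unit which satisfies (\ref{PAP}) for all $d$ also satisfies
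(\ref{B}).

Our main result (Theorem~\ref{MT}) gives the exact range of Hertweck's formula:
\begin{quote}
\emph{Let $n=p^{a}m$ with $p\nmid m$. Then \textup{(\ref{B})} holds for all
finite groups $G$, all units of order $n$ in $\NU{\ZZ G}$ and all $\varphi$ if
and only if $a=0$, $m=1$ or $m$ is a prime.}
\end{quote}
For the remaining orders no other formula can take its place, since we obtain
units which have the partial augmentations of a group element but not its Brauer
character values. We also determine, for each order, the least Fitting length of
a solvable group in which (\ref{B}) fails. Similarly, for a divisor $d$ of $n$,
the relation (\ref{PAP}) holds for all units of order $n$ if and only if $d=1$,
$d=n$ or $n/d$ is a prime (Corollary~\ref{CorPAP}).

The affirmative parts are proved in Sections~\ref{Sec:PA} and \ref{Sec:BC}.
Section~\ref{Sec:LP} contains a criterion for the existence of a unit with
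prescribed partial augmentations. It is applied to metabelian groups in
Section~\ref{Sec:met}, to groups of Fitting length three in
Section~\ref{Sec:F3}, and to symmetric and alternating groups in
Section~\ref{Sec:sym}.

\section{Partial augmentations}\label{Sec:PA}

For a prime $\ell$, the subscripts $\ell$ and $\ell'$ denote the $\ell$-part and
the $\ell'$-part of an integer or of an element of finite order. We use without
further mention that for a torsion unit $u$ in $\NU{\ZZ G}$, the partial
augmentation $\eps_{x}(u)$ vanishes unless the order of $x$ divides that of $u$
\cite[Theorem~2.3]{He07}.

Throughout, $C=\lara{c}$ is a cyclic group of order $n$. Let $\OO$ be $\ZZ$ or
the ring of integers of an $\ell$-adic field. A \emph{$(G,C)$-lattice} over $\OO$
is an $(\OO G,\OO C)$-bimodule $N$ which is finitely generated and projective
over $\OO G$. We let $(g,c^{i})\in G\times C$ act by $v\mapsto g^{-1}vc^{i}$, and
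write $\chi_{N}$ for the resulting character. We call $N$ \emph{projective} if it
is projective over $\OO[G\times C]$. For instance $N\otimes\OO C$ is projective,
being induced from $G$. If $K$ is a normal subgroup of $G$, the coinvariants
$N_{K}$ form a $(G/K,C)$-lattice whose character depends only on $\chi_{N}$. So
$\delta_{K}$ is defined for virtual characters $\delta$ of $G\times C$.

If $u\in\NU{\ZZ G}$ and $u^{n}=1$, let $[u]$ be the lattice $\ZZ G$ on which $c$
acts as right multiplication by $u$. The same symbol is used for its scalar
extensions and for its character, which is given by
\begin{equation}\label{char}
[u](g,c^{i})=\abs{\mathrm{C}_{G}(g)}\,\eps_{g}(u^{i})
\end{equation}
(see \cite[(38.12)]{Se93}).

The first half of the next proof adapts the idea behind Carlson's theorem that
an indecomposable module has a connected variety \cite{Ca84}.

\begin{theorem}\label{top}
Let $u$ be a unit of order $n$ in $\NU{\ZZ G}$, and let $r$ be a prime divisor
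of $n$. Then \textup{(\ref{PAP})} holds for $d=n/r$.
\end{theorem}
\begin{proof}
Set $z=c^{n/r}$. For $y\in G$ with $y^{r}=1$, let $Z_{y}=\lara{(y,z)}$, a subgroup
of order $r$ of $G\times C$. Say that a $(G,C)$-lattice over $\ZZ_{r}$
\emph{sits at} $y$ if it is not projective over $Z_{y}$.

We claim that if an indecomposable $N$ sits at $y$ and at $y'$, then $y\sim y'$.
Let $\lambda$ be a faithful linear character of $C$, and let
$\eta\in H^{2}(C,\ZZ)$ be its first Chern class. Up to a factor prime to $n$,
this is the class of the extension $0\to\ZZ\to\ZZ C\to\ZZ C\to\ZZ\to0$. Since
$N\otimes\ZZ C$ is projective, $\eta$ acts bijectively on the Tate cohomology
$\widehat{\Ext}^{*}_{\ZZ_{r}[G\times C]}(N,N)$. The part $\Lambda$ of degree zero
is the stable endomorphism ring of $N$, a local ring. For
$\alpha\in H^{2i}(G,\ZZ)$, $i>0$, define $\alpha_{N}\in\Lambda$ by
$\alpha\cdot1_{N}=\eta^{i}\cdot\alpha_{N}$.

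We have $H^{*}(Z_{y},\ZZ)=\ZZ[\eta]/(r\eta)$, so $\alpha$ restricts on $Z_{y}$ to
$\alpha(y)\eta^{i}$, for an integer $\alpha(y)$ which is unique modulo $r$.
Restriction to $Z_{y}$ maps $\Lambda$ to a nonzero ring, and maps $\alpha_{N}$ to
$\alpha(y)$. Hence $\alpha_{N}-\alpha(y)$ is not a unit of $\Lambda$. The same
holds for $y'$, and as $\Lambda$ is local, $\alpha(y)\equiv\alpha(y')\bmod r$.
Apply this to the Chern classes of a complex representation of $G$. If $y$ and
$y'$ have the eigenvalue $\lambda(z)^{j}$ with multiplicities $m_{j}$ and
$m_{j}'$, we obtain
\[ \prod_{j=1}^{r-1}(1+jX)^{m_{j}}=\prod_{j=1}^{r-1}(1+jX)^{m_{j}'}
\quad\text{in $\FF_{r}[X]$.} \]
Thus $m_{j}=m_{j}'$ for $0<j<r$, and then also for $j=0$. So all characters of
$G$ agree on $y$ and $y'$, which proves the claim.

Suppose that $\chi_{N}(g,c)\neq0$. As $(g,c)$ is $r$-singular, $N$ is not
projective over the cyclic group $\lara{(g,c)}$, and hence not over its subgroup
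of order $r$. That subgroup cannot lie in $G$, so it is $Z_{y}$ with
$y=g_{r}^{n/r}$. Thus $N$ sits at $g_{r}^{n/r}$.

Now decompose $[u]$ over $\ZZ_{r}$ into indecomposable lattices
$N_{0},\dotsc,N_{t}$. Since $[u]_{G}$ is the trivial lattice $\ZZ_{r}$, we may
assume that $(N_{0})_{G}=\ZZ_{r}$ and $(N_{j})_{G}=0$ for $j>0$. The average of
$\chi_{N_{j}}(g,c)$ over $g\in G$ is the trace of $c$ on $(N_{j})_{G}$, so it is
$1$ for $j=0$ and $0$ otherwise. In particular $N_{0}$ sits at some element
$y_{0}$. For each $j$, the elements $g$ contributing to this average have
$g_{r}^{n/r}$ in a single conjugacy class. If $x^{n}=1$ then
$x_{r}^{n/r}=x^{n/r}$, so (\ref{char}) gives
\[ \sum_{x^{G}:\;x^{n/r}\sim y}\eps_{x}(u)=
\begin{cases}1&\text{if $y\sim y_{0}$,}\\0&\text{otherwise.}\end{cases} \]
Apply the same reasoning to $u^{n/r}$, using a decomposition over
$G\times\lara{z}$ which refines the given one. It shows that $\eps_{y}(u^{n/r})$
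is $1$ for $y\sim y_{1}$ and $0$ otherwise, where some summand of the restriction
of $N_{0}$ sits at $y_{1}$. Then $N_{0}$ sits at $y_{1}$, so $y_{1}\sim y_{0}$.
\end{proof}

The next theorem goes in the opposite direction. It will be proved in
Sections~\ref{Sec:LP}--\ref{Sec:sym}.

\begin{theorem}\label{ex}
Let $d$ be a divisor of $n$, and let $r$ and $s$ be primes, possibly equal, such
that $rs$ divides $n/d$. Then there are a finite group $G$ and elements $w\in G$
and $u\in\NU{\ZZ G}$, both of order $n$, with the following properties.
\begin{enumerate}
\item[(a)] If $d\nmid i$, then $u^{i}$ and $w^{i}$ have the same partial
augmentations.
\item[(b)] If $j$ is prime to $rs$, then $\eps_{g}(u^{dj})=-d$ for some $g\in G$
which is not conjugate to $w^{dj}$.
\end{enumerate}
One can take $G$ to be metabelian if $r\neq s$, and solvable of Fitting length
three if $r=s$. In both cases one can also take any symmetric or alternating
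group of sufficiently large degree.
\end{theorem}

By \cite[Theorem~2.5]{MRSW87}, a torsion unit $u$ is rationally conjugate to a
group element exactly when $u^{d}$ has a single nonzero partial augmentation for
each divisor $d$ of its order. We can now say when it is enough to look at $u$
itself.

\begin{corollary}\label{CorPAP}
Let $n$ be a natural number, and let $G$ range over all finite groups.
\begin{enumerate}
\item[(i)] For $d\mid n$, the relation \textup{(\ref{PAP})} holds for all units
of order $n$ in $\NU{\ZZ G}$ if and only if $d=1$, $d=n$ or $n/d$ is a prime.
\item[(ii)] All units of order $n$ in $\NU{\ZZ G}$ with a single nonzero partial
augmentation are rationally conjugate to group elements if and only if $n$ has
at most two prime factors, counted with multiplicity.
\end{enumerate}
\end{corollary}
\begin{proof}
The cases $d=1$ and $d=n$ of (\ref{PAP}) are clear, and Theorem~\ref{top} applies
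if $n/d$ is a prime. These are all the divisors of $n$ if $n$ has at most two
prime factors. If $d>1$ and $n/d$ is composite, Theorem~\ref{ex} provides a unit
$u$ with a single nonzero partial augmentation such that $u^{d}$ has a negative
one. Such a $d$ exists as soon as $n$ has three prime factors.
\end{proof}

\section{Brauer character values}\label{Sec:BC}

Fix a prime $p$. We say that (\ref{B}) holds for a unit $u$ if it holds for all
Brauer characters of $G$ relative to $p$. Congruences are understood in the ring
of algebraic integers. The $p$-regular case being Hertweck's theorem, our main
result deals with all other orders.

\begin{theorem}\label{MT}
Let $n=p^{a}m$ with $a\geq1$ and $p\nmid m$. For units of order $n$ in
$\NU{\ZZ G}$, the relation \textup{(\ref{B})} always holds modulo $p$. Moreover:
\begin{enumerate}
\item[(i)] If $m=1$ or $m$ is a prime, it holds for every finite group $G$.
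\item[(ii)] If $m=r^{b}$ for a prime $r$ and $b\geq2$, it holds whenever
$G/\mathrm{O}_{r'}(G)$ has a normal Sylow $r$-subgroup, and so for solvable $G$
of Fitting length at most two. It fails for a solvable group of Fitting length
three.
\item[(iii)] If $m$ has two distinct prime divisors, it holds for nilpotent $G$
and fails for a metabelian group.
\item[(iv)] If $m$ is composite, it fails for all but finitely many symmetric
and alternating groups.
\end{enumerate}
In each case of failure, the unit can be chosen to have the partial
augmentations of a group element, and to violate \textup{(\ref{B})} modulo
$p^{2}$.
\end{theorem}
\begin{proof}
Let $u$ have order $n$. For a $p$-regular element $y$ of $G$, set
\[ D_{y}=\eps_{y}(u_{p'})-\sum_{x^{G}:\;x_{p'}\sim y}\eps_{x}(u). \]
By \cite[Theorem~3.2]{He07}, applied to $u_{p'}$, the two sides of (\ref{B})
differ by $\sum_{y^{G}}D_{y}\varphi(y)$, summed over the $p$-regular classes. The
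determinant of the Brauer character table is prime to $p$. Hence (\ref{B}) holds,
or holds modulo a power of $p$, if and only if all $D_{y}$ vanish, or are
divisible by that power.

Let $q$ be a power of $p$ with $q\geq p^{a}$ and $q\equiv1\bmod m$. Then
$u^{q}=u_{p'}$, and $x^{q}=x_{p'}$ whenever $x^{n}=1$. Taking $q$-th powers
induces an additive map on $\ZZ G/([\ZZ G,\ZZ G]+p\ZZ G)$, see
\cite[\S7]{Se93}. Therefore $p\mid D_{y}$.

If $m=1$, both sides of (\ref{B}) equal $\varphi(1)$. Let $m$ be a prime. Only
elements $y$ with $y^{m}=1$ need to be considered, and taking $p^{a}$-th powers
permutes their classes. For an ordinary character $\chi$, the values
$\chi(u^{p^{a}})$ and $\chi(y^{p^{a}})$ arise from $\chi(u_{p'})$ and $\chi(y)$
by the same Galois automorphism. Hence
$\eps_{y}(u_{p'})=\eps_{y^{p^{a}}}(u^{p^{a}})$. Also, if $x^{n}=1$, then
$x_{p'}\sim y$ if and only if $x^{p^{a}}\sim y^{p^{a}}$. So $D_{y}=0$ by
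Theorem~\ref{top}, and (i) follows.

Let $m=r^{b}$, and suppose that $\bar{G}=G/\mathrm{O}_{r'}(G)$ has a normal Sylow
$r$-subgroup $P$. The $r$-part of the image $\bar{u}$ maps to $1$ in
$\ZZ[\bar{G}/P]$. By a theorem of Hertweck (see \cite{Ma17}), a torsion unit
which maps to $1$ modulo a normal $r$-subgroup is conjugate in the $r$-adic group
ring to a group element. So $\bar{u}_{r}$ is conjugate in $\ZZ_{r}\bar{G}$ to some
$h\in P$. This implies that $\eps_{\bar{x}}(\bar{u})=0$ unless $\bar{x}_{r}\sim h$
\cite[Lemma~2.2]{He08}. Two $r$-elements of $G$ are conjugate if and only if
their images in $\bar{G}$ are. Thus for an $r$-element $y$, both terms of $D_{y}$
are $1$ if $\bar{y}\sim h$, and $0$ otherwise. For all other $y$ both terms
vanish.

If $G$ is nilpotent, $u$ is rationally conjugate to a group element by Weiss's
theorem \cite{We91}, so all $D_{y}$ vanish.

Finally, suppose that $rs\mid m$ for primes $r$ and $s$, and apply
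Theorem~\ref{ex} with $d=p$. By (a), $u$ has the partial augmentations of $w$, so
$D_{y}=\eps_{y}(u^{q})-\eps_{y}(w^{q})$ with $q$ as above. By (b) with $j=q/p$,
we have $D_{y}=-p$ for some $y$. This gives all the negative assertions.
\end{proof}

\begin{remark}
Hertweck's theorem is valid for units in $RG$, where $R$ is a $p$-adic ring
containing enough roots of unity. Over such $R$ it extends to no order $n$
divisible by $p$. Take $G=\lara{w}\times\lara{y}$ with $w$ of order $n$ and $y$ of
prime order different from $p$. Let $\hat{y}$ be the average of the powers of
$y$, and let $\zeta\in R$ have order $p$. The unit
$u=w(\hat{y}+\zeta(1-\hat{y}))$ has order $n$. For a linear Brauer character which
is trivial on $w$ and nontrivial on $y$, the two sides of (\ref{B}) are $1$ and
$\zeta$. Thus Theorem~\ref{MT}(i) depends on integrality at primes other
than~$p$.
\end{remark}

\section{A converse to the Luthar--Passi method}\label{Sec:LP}

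The Luthar--Passi method excludes a system of partial augmentations by showing
that some eigenvalue would have negative multiplicity. We show that, conversely,
the partial augmentations of a group element can be perturbed when the relevant
multiplicities are large. As in the work of Cliff and Weiss \cite{CW00} and of
Eisele and Margolis \cite{EM18}, a bimodule is first constructed at each prime,
and the local solutions are then patched together.

For each prime $\ell$, fix a finite field $k$ of characteristic $\ell$ which
splits all groups under consideration. Let $\OO$ be the unramified extension of
$\ZZ_{\ell}$ with residue field $k$. A \emph{simple module} will be a simple right
$kG$-module, for one of these fields. When $\ell$ is given, $\delta\equiv\delta'$
means that $\delta-\delta'$ is an integral combination of characters of
projective lattices over $\ZZ_{\ell}$. If $I$ is the augmentation ideal of
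$\ZZ_{\ell}C$, then for every $(G,C)$-lattice $N$,
\begin{equation}\label{neg}
-\chi_{N}\equiv\chi_{N\otimes I}.
\end{equation}
For a $kG$-module $S$ with Brauer character $\varphi$, a virtual character
$\delta$ of $G\times C$ and an $\ell$-regular element $c'$ of $C$, set
\[ \lara{S,\delta}(c')=\frac{1}{\abs{G}}
\sum_{g\text{ $\ell$-regular}}\varphi(g)\,\delta(g,c'). \]
The eigenspaces of $c'$ on $\OO\otimes N$ are projective $\OO G$-modules. So by
the orthogonality relations, $\lara{S,\chi_{N}}$ is the Brauer character of the
$kC$-module $S\otimes_{G}N$. For $N=[u]$ this is again Hertweck's formula.

\begin{lemma}\label{strip}
Let $X$ be a $(G,C)$-lattice over $\ZZ_{\ell}$ without nonzero projective
summands, and let $S$ be a simple module of characteristic $\ell$. Then the
$kC$-module $S\otimes_{G}X$ has no nonzero projective summand.
\end{lemma}
\begin{proof}
By the Krull--Schmidt theorem, $\OO\otimes X$ has no nonzero projective summand
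either, so we may work over $\OO$. Suppose that $S\otimes_{G}X$ maps onto
$Q/\ell Q$ for an indecomposable projective $\OO C$-module $Q$. The adjoint map
$X\to S^{*}\otimes_{\OO}Q$ is onto, because its target has a simple top and the
induced map to the top is nonzero. Let $P$ be the projective cover of the left
$\OO G$-module $S^{*}$. The kernel $\mathrm{rad}(P)\otimes Q$ of
$P\otimes Q\to S^{*}\otimes Q$ is a summand of a module coinduced from $G$. As $X$
is projective over $G$, it follows that
$\Ext^{1}(X,\mathrm{rad}(P)\otimes Q)=0$. So our map lifts to a map
$X\to P\otimes Q$. This is onto by Nakayama's lemma, and therefore splits, a
contradiction.
\end{proof}

\begin{proposition}\label{real}
Let $K\neq1$ be a normal subgroup of $G$, let $w\in G$ have order $n>1$, and set
$\tau=1/(5n)$. Let $\delta$ be an integral combination of characters of
$(G,C)$-lattices over $\ZZ$ which vanishes on $G\times1$ and has $\delta_{K}=0$.
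Suppose that for each prime $\ell$ there is a $(G,C)$-lattice $N$ over
$\ZZ_{\ell}$, with $N_{K}=0$ and $\delta\equiv\chi_{N}$, such that every simple
module $S$ of characteristic $\ell$ on which $K$ acts nontrivially satisfies:
\begin{enumerate}
\item[(1)] $S$ has a free $k\lara{w}$-summand of codimension at most $\tau\dim S$;
\item[(2)] $S\otimes_{G}N$ has a projective summand of codimension at most
$\tau\dim S$;
\item[(3)] the values of $\lara{S,\delta}$ have absolute value at most
$\tau\dim S$.
\end{enumerate}
Then there is a unit $u$ of order $n$ in $\NU{\ZZ G}$ with character
$[u]=[w]+\delta$.
\end{proposition}
\begin{proof}
First fix $\ell$. Write $[w]\oplus N=X_{0}\oplus X_{1}$, where $X_{1}$ is
projective and $X_{0}$ has no nonzero projective summand. Then
$\theta=[w]+\delta-\chi_{X_{0}}$ is a virtual projective character. Over $\OO$,
the indecomposable projective lattices are indexed by the pairs $(S,\xi)$ of a
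simple module and a linear character of $C_{\ell'}$. The corresponding
coefficient of $\theta$ is
\[ \mu(S,\xi)=\frac{1}{n}\sum_{c'\in C_{\ell'}}\lara{S,\theta}(c')\,\xi(c')^{-1}. \]
If $K$ acts trivially on $S$, then $S\otimes_{G}N=0$ and $\lara{S,\delta}=0$. So
$\lara{S,\theta}=\lara{S,\chi_{X_{1}}}$ and $\mu(S,\xi)\geq0$. Otherwise (1), (2)
and Lemma~\ref{strip} give $\dim(S\otimes_{G}X_{0})\leq2\tau\dim S$. Using (1) and
(3), we see that $\lara{S,\theta}$ differs by at most $4\tau\dim S$ from the
function with value $\dim S$ at $1$ and value $0$ elsewhere. As $4n\tau<1$, it
follows that $\mu(S,\xi)>0$.

Thus $\theta$ is the character of a projective lattice $X_{2}$. This lattice can
be taken over $\ZZ_{\ell}$, since nonisomorphic indecomposable projectives over
$\ZZ_{\ell}$ have no common summand over $\OO$. The lattice
$L_{\ell}=X_{0}\oplus X_{2}$ has character $[w]+\delta$. Over $\ZZ_{\ell}G$ it is
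projective with the regular character, so it is free of rank one. The projective
lattices $(X_{1})_{K}$ and $(X_{2})_{K}$ have the same character, whence
\begin{equation}\label{quot}
(L_{\ell})_{K}\cong[w]_{K}.
\end{equation}

We now know that $[w]+\delta$ is a proper character. Being a difference of
characters of rational representations, it is afforded by one. So it is the
character of $\QQ G$ with $c$ acting as right multiplication by some $a\in\QQ G$
with $a^{n}=1$. Let $f$ be the central idempotent with $\QQ Gf=\QQ[G/K]$. As
$\delta_{K}=0$, we may assume that $af=wf$.

For each $\ell$ there is a unit $t_{\ell}$ of $\QQ_{\ell}G$ with
\[ t_{\ell}^{-1}at_{\ell}\in\ZZ_{\ell}G,\qquad t_{\ell}f=f. \]
Indeed, for almost all $\ell$ we can and do take $t_{\ell}=1$. For the other
primes, $L_{\ell}$ provides a conjugate $a_{\ell}$ of $a$ in $\ZZ_{\ell}G$. By
(\ref{quot}), and since units lift from $\ZZ_{\ell}[G/K]$ to $\ZZ_{\ell}G$, we can
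arrange that $a_{\ell}f=wf$. The conjugating unit can then be taken to be $1$ in
$\QQ_{\ell}Gf$.

Let $A$ be a simple component of $\QQ G(1-f)$. The inequalities $\mu(S,\xi)>0$,
for a prime $\ell\nmid\abs{G}$, show that every $n$-th root of unity is an
eigenvalue of $a$ on $A$. So $a$ has order $n$, and the component $e$ in $A$ of
the idempotent $\frac{1}{n}\sum_{i=1}^{n}a^{i}$ is neither $0$ nor $1$. The algebra
$eAe$ commutes with $a$, and reduced norms of central simple algebras over
$\ell$-adic fields are surjective \cite[\S33]{Re75}. Multiplying $t_{\ell}$ on the
left by a unit commuting with $a$, we may therefore assume that it has reduced
norm $1$ in each such $A$.

Since $A$ is not a division algebra, its group of elements of reduced norm $1$
is noncompact at infinity. By strong approximation \cite[Theorem~7.12]{PR94},
this group is dense in its finite adelic points. Hence there is a unit $t$ of
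$\QQ G$ such that $t_{\ell}^{-1}t$ is a unit of $\ZZ_{\ell}G$ for all $\ell$. Then
$u=t^{-1}at$ lies in $\ZZ G$, and it has augmentation one because $af=wf$.
\end{proof}

For the rest of the paper, $n$, $d$, $r$ and $s$ are as in Theorem~\ref{ex}, and
$C_{0}=\lara{c^{d}}$. When $[x]$ is formed as a lattice for $C_{0}$, the generator
$c^{d}$ acts through $x$. Inducing from $C_{0}$ to $C$ multiplies character values
on $G\times C_{0}$ by $d$, and gives the value zero elsewhere. All our
perturbations $\delta$ will vanish outside $G\times C_{0}$, which accounts for
property (a).

\section{Metabelian groups}\label{Sec:met}

Let $r\neq s$. The groups in this section are modeled on those of \cite{EM18}.
The difference is that our unit will have order $n$ modulo the abelian normal
subgroup.

Fix a prime $e\nmid n$. For $t\in\{r,s\}$, let $F_{t}$ be a finite field of
characteristic $t$ whose order $q_{t}$ is large and congruent to $1$ modulo
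$en_{t'}$. The group $E_{t}$ of $e$-th powers in $F_{t}^{\times}$ contains an
element $\xi_{t}$ of order $n_{t'}$. Let $A_{t}$ be the additive group of the ring
$F_{t}[X]/(X^{n_{t}})$, and let $K_{t}\cong F_{t}$ be the unique minimal ideal of
this ring. Set
\[ G=(A_{r}\times A_{s})\rtimes(E_{r}\times E_{s}\times\lara{w}),\qquad
K=K_{r}\times K_{s}. \]
Here $E_{t}$ acts by scalars on $A_{t}$ and trivially on the other factor. The
element $w$, of order $n$, acts on $A_{t}$ as multiplication by the unit
$\xi_{t}(1+X)$ of order $n$.

If $w^{i}\neq1$, then $[A_{t},w^{i}]$ is a nonzero ideal, so it contains $K_{t}$.
Thus $w^{i}$ fixes no character of $A_{r}\times A_{s}$ which is nontrivial on $K$.
By Clifford's theorem, a simple module on which $K$ acts nontrivially is free over
$\lara{w}$. This is condition (1) of Proposition~\ref{real}.

Choose nontrivial elements $x_{t},x_{t}'$ of $K_{t}$ in different $E_{t}$-orbits.
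Let $\delta$ be induced from the virtual character
\[ \delta_{0}=[x_{r}x_{s}]-[x_{r}'x_{s}]-[x_{r}x_{s}']+[x_{r}'x_{s}'] \]
of $G\times C_{0}$. It vanishes on $G\times1$, and $\delta_{K}=0$.

Let $\ell$ be a prime. By symmetry we may assume that $\ell\neq s$. Consider the
Frobenius group $F=K_{s}\rtimes E_{s}$. Over $\ZZ_{\ell}$, the $(F,C_{0})$-lattices
$[x_{s}]$ and $[x_{s}']$ are projective modules for $F\times C_{0}/C_{0}^{s}$. Let
$P$ and $P'$ be what remains of them after common summands have been canceled.
For a simple $kF$-module $T$ and an $s$-th root of unity $\xi$, at least one of
$T\otimes_{F}P$ and $T\otimes_{F}P'$ has zero $\xi$-eigenspace. The dimensions of
these two eigenspaces differ by as much as the multiplicities of $\xi$ as an
eigenvalue of $x_{s}$ and of $x_{s}'$ on $T$.

If $K_{s}$ acts trivially on $T$, this difference is zero. Hence
$P_{K_{s}}=P'_{K_{s}}=0$. Otherwise $T$ is the reduction of an ordinary
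irreducible module of dimension $\abs{E_{s}}$. Nontrivial elements of $K_{s}$ have
centralizer $K_{s}$ in $F$, so the character values on them have absolute value
at most $\sqrt{q_{s}}$. The difference is then at most $2\sqrt{q_{s}}$. Passing to
composition factors, we obtain for every $kF$-module $T$
\[ \dim\bigl(T\otimes_{F}(P\oplus P')\bigr)\leq\gamma\dim T,\qquad
\gamma=\frac{2se\sqrt{q_{s}}}{q_{s}-1}. \]

Now $\delta_{0}$ is obtained from $([x_{r}]-[x_{r}'])\otimes(\chi_{P}-\chi_{P'})$
by inducing from $K_{r}\times F$ to $G$. Hence $\delta=\chi_{N^{+}}-\chi_{N^{-}}$
for $(G,C)$-lattices $N^{\pm}$ with $N^{\pm}_{K}=0$ and
$\dim(S\otimes_{G}N^{\pm})\leq d\gamma\dim S$ for all $S$. Set
$N=N^{+}\oplus(N^{-}\otimes I)$. Then $\delta\equiv\chi_{N}$ by (\ref{neg}), and
conditions (2) and (3) hold once $nd\gamma\leq\tau$. This is true, for all $\ell$
at once, if $q_{r}$ and $q_{s}$ are large enough.

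Proposition~\ref{real} yields a unit $u$ with $[u]=[w]+\delta$. Let $j$ be prime
to $rs$. As $w$ acts on $K_{t}$ like an element of $E_{t}$, the $j$-th powers of
the four elements occurring in $\delta_{0}$ lie in four distinct classes of $G$.
None of them is conjugate to $w^{dj}$, which lies outside $K$. By (\ref{char}),
property (b) holds with $g=(x_{r}'x_{s})^{j}$.

\section{Groups of Fitting length three}\label{Sec:F3}

Let $G_{1}$ be a finite group, and let $\delta_{1}$ be an integral combination of
characters of $(G_{1},C)$-lattices over $\ZZ$. Call $\delta_{1}$
\emph{negligible} if it vanishes on $G_{1}\times1$, if $(\delta_{1})_{G_{1}}=0$,
and if for each prime $\ell$ there is a $(G_{1},C)$-lattice $N$ over $\ZZ_{\ell}$
with $N_{G_{1}}=0$ and $\delta_{1}\equiv\chi_{N}$. The same definition applies to
$C_{0}$, and induction from $C_{0}$ to $C$ preserves the property. The case $r=s$
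rests on the following lemma.

\begin{lemma}\label{exotic}
Suppose that $r^{2}$ divides $\abs{C_{0}}$ and that
$H^{1}(G_{1},\FF_{r})=H^{2}(G_{1},\FF_{r})=0$. If $y\in G_{1}$ has order $r$, then
the virtual character $[1]-[y]$ of $G_{1}\times C_{0}$ is negligible.
\end{lemma}
\begin{proof}
Only the existence of the lattices $N$ needs proof. By (\ref{neg}), the virtual
characters which admit such an $N$ at a given prime $\ell$ form a group.

Let $\ell\neq r$, and let $\hat{y}$ be the average of the powers of $y$. Both $[1]$
and $[y]$ decompose as
$\ZZ_{\ell}G_{1}\hat{y}\oplus\ZZ_{\ell}G_{1}(1-\hat{y})$. Their first summands
agree, and their second summands have zero coinvariants. This settles
$\ell\neq r$.

Let $\ell=r$, and let $0\to X\to P_{2}\to P_{1}\to P_{0}\to\ZZ_{r}\to0$ be the
beginning of a minimal projective resolution over $\ZZ_{r}G_{1}$. We have
$(P_{0})_{G_{1}}=\ZZ_{r}$. By minimality
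$\Hom_{G_{1}}(P_{i},\FF_{r})=H^{i}(G_{1},\FF_{r})$, so
$(P_{1})_{G_{1}}=(P_{2})_{G_{1}}=0$. Let $C_{0}$ act trivially on these modules.
With $P_{\bullet}=(P_{2}\to P_{1}\to P_{0})$ we have a triangle
\[ P_{\bullet}\longrightarrow\ZZ_{r}\longrightarrow\Sigma^{3}X\longrightarrow
\Sigma P_{\bullet} \]
in the derived category of $\ZZ_{r}[G_{1}\times C_{0}]$, where $\Sigma$ is the
shift.

The lattice $[y]$ is the permutation lattice on the cosets of
$\Delta=\lara{(y,c^{d})}\cong C_{0}$. So the composite of the augmentation
$[y]\to\ZZ_{r}$ with $\ZZ_{r}\to\Sigma^{3}X$ is a class in $H^{3}(\Delta,X)$. This
class is inflated from $H^{3}(\lara{y},X)$. By periodicity, an element of the
latter group is the product of a class in $H^{1}(\lara{y},X)$ and a generator of
$H^{2}(\lara{y},\ZZ)$. The first factor is killed by $r$. The second becomes
divisible by $\abs{C_{0}}/r$, hence by $r$, upon inflation to $\Delta$. Thus the
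composite is zero, and the augmentation lifts to a morphism $[y]\to P_{\bullet}$.

Let $Z$ be the cone of this morphism. It is a perfect complex over
$\ZZ_{r}G_{1}$. Its derived $G_{1}$-coinvariants vanish, because those of $[y]$
and of $P_{\bullet}$ are both $\ZZ_{r}$ and the morphism respects the
augmentations. Resolve $Z$ by a right bounded complex $Q_{\bullet}$ of projective
$(G_{1},C_{0})$-lattices, and let $N$ be the cokernel of $Q_{j+1}\to Q_{j}$ for a
large even $j$. Then $N$ is projective over $G_{1}$, and comparing Euler
characteristics gives
\[ \chi_{N}\equiv\chi_{P_{0}}-\chi_{P_{1}}+\chi_{P_{2}}-[y]. \]
The complex $(Q_{\bullet})_{G_{1}}$ of projective $\ZZ_{r}C_{0}$-modules is exact
and right bounded, so it splits. Hence $N_{G_{1}}$ is projective. After removing
the projective summands of $N$ we have $N_{G_{1}}=0$, by Lemma~\ref{strip} for the
trivial module. Finally, $P_{1}$, $P_{2}$ and a complement of $P_{0}$ in $[1]$ all
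have zero coinvariants, and the lemma follows.
\end{proof}

\begin{proposition}\label{real2}
Let $\delta_{1}$ be a negligible virtual character of $G_{1}\times C$, with
$G_{1}\neq1$, and let $H=\lara{w}\times G_{1}$ with $w$ of order $n$. Then there is
$\sigma>0$ with the following property. Let $H\leq G$ and
$G_{1}\leq K\trianglelefteq G$. Suppose that each simple module $S$ on which $K$
acts nontrivially has a $kH$-summand which is induced from $G_{1}$ and has
codimension at most $\sigma\dim S$. Then there is a unit $u$ of order $n$ in
$\NU{\ZZ G}$ with $[u]=[w]+\delta$, where $\delta$ is obtained from
$[w]\otimes\delta_{1}$ by inducing from $H$ to $G$.
\end{proposition}
\begin{proof}
Write $\delta_{1}=\chi_{L^{+}}-\chi_{L^{-}}$, and for each $\ell$ choose a lattice
$N_{\ell}$ as in the definition of negligibility. For $\ell\nmid n$ all
$(G_{1},C)$-lattices are projective, and we take $N_{\ell}=0$. So the ranks of
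$L^{\pm}$ and of all $N_{\ell}$ have a common bound $\rho\geq1$. Set
$\sigma=\tau/(2\rho)$.

Let $L$ be one of these lattices, and let $\tilde{L}$ be induced from the
$(H,C)$-lattice $[w]\otimes L$ to $G$. A summand $k\lara{w}\otimes T$ of the
$kH$-module $S$ contributes to $S\otimes_{G}\tilde{L}$ the free $kC$-module
$kC\otimes(T\otimes_{G_{1}}L)$. Hence $S\otimes_{G}\tilde{L}$ has a free summand of
codimension at most $\rho\sigma\dim S$. For $L=N_{\ell}$ this gives condition (2)
of Proposition~\ref{real}, with $N=\tilde{N}_{\ell}$. For $L=L^{\pm}$ it gives (3)
at the elements $c'\neq1$, while $\lara{S,\delta}(1)=0$. Condition (1) is clear,
and $G_{1}\leq K$ implies that $N_{K}=0$ and $\delta_{K}=0$.
\end{proof}

\subsection*{The group}
Let $r=s$. The numbers $(r^{i}-1)/(r-1)$, for odd primes $i$, are odd and pairwise
coprime. So there is an odd prime $e\nmid n$ modulo which $r$ has odd order, and
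then $-1$ is not a power of $r$ modulo $e$. Let $\lara{v}$ have order $e$, let
$B_{1}$ be a nontrivial simple submodule of $\FF_{r}\lara{v}$, and set
$G_{1}=B_{1}\rtimes\lara{v}$. The eigenvalues of $v$ on $H^{1}(B_{1},\FF_{r})$ and
$H^{2}(B_{1},\FF_{r})$ have the form $\zeta^{r^{i}}$ or $\zeta^{r^{i}+r^{i'}}$ for a
fixed $\zeta$ of order $e$. None of them is $1$, so
$H^{1}(G_{1},\FF_{r})=H^{2}(G_{1},\FF_{r})=0$. Choose $1\neq y\in B_{1}$, and let
$\delta_{1}$ be induced from $[1]-[y]$. It is negligible by Lemma~\ref{exotic}.

For a large integer $h$, consider the nilpotent group
\[ E=\prod_{t\mid n}\bigl((\ZZ/t^{h})\wr(\ZZ/n_{t})\bigr)=D\rtimes\lara{w}, \]
where $t$ runs over the prime divisors of $n$, $D$ is the product of the base
groups, and $w$ generates the product of the top groups. Over a large finite field
of characteristic $e$, the tensor product of the natural monomial modules of the
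factors is faithful and irreducible, and $w$ fixes a nonzero vector in it. As an
$\FF_{e}E$-module it is a sum of copies of one simple module $V$. So $V$ is
faithful, and we may identify $v$ with a nonzero vector of $V$ fixed by $w$.

The affine group $\bar{G}=V\rtimes E$ permutes the set $V$. Let $B$ be the
augmentation submodule of the permutation module $\FF_{r}V$, and set
\[ G=B\rtimes\bar{G},\qquad K=BV. \]
Then $G$ has Fitting length three. We have $B_{1}\leq B$, and $w$ centralizes
$G_{1}=B_{1}\lara{v}\leq K$. We show that the hypothesis of
Proposition~\ref{real2} holds for large $h$. Note that $\sigma$ does not depend
on $h$.

\subsection*{The simple modules}
Let $K$ act nontrivially on $S$. Put $A=B$ if $B$ acts nontrivially, and $A=V$
otherwise. By Clifford's theorem, $S$ is the sum of weight spaces of equal
dimension for $A$, and the weights form an orbit $\Omega$ of $\bar{G}$ on the
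nontrivial characters of $A$. The weight spaces whose stabilizer in $H$ lies in
$G_{1}$ add up to a $kH$-summand induced from $G_{1}$. As $B$ acts trivially on
$\Omega$ and $e\nmid n$, each of the other weights is fixed by an element $z$ of
$\lara{w}$ of some prime order $t$. So it suffices to show that such a $z$ fixes
at most $2^{1-h}\abs{\Omega}$ weights. Note that $[D,z]$ is normal in $E$ and
contains an element of order $t^{h}$.

Let $A=V$. Then $E$ acts faithfully and transitively on $\Omega$. So the orbits
of $[D,z]$ have a common length, which is at least $t^{h}$. A given weight is
therefore fixed by a proportion of at most $2^{-h}$ of the elements of the coset
$z[D,z]$. All these elements are conjugate to $z$, so $z$ fixes at most
$2^{-h}\abs{\Omega}$ weights. The same count shows that
$\abs{\chi(z)}\leq2^{-h}\chi(1)$ for each ordinary irreducible character $\chi$ of
$\bar{G}$ which is nontrivial on $V$.

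Let $A=B$. As $[B,V]=B$, the group $V$ acts nontrivially on $\Omega$. It is the
only minimal normal subgroup of $\bar{G}$, so $\bar{G}$ acts faithfully. Hence the
orbits of the normal subgroup $V[D,z]$ have length at least $t^{h}$. In the
permutation character $\pi$ of $\bar{G}$ on $\Omega$, the irreducible constituents
which are trivial on $V[D,z]$ thus have total degree at most $2^{-h}\abs{\Omega}$.
Those which are trivial on $V$ but not on $[D,z]$ vanish at $z$, since $z$ fixes
none of their $D$-weights. The others were estimated in the last paragraph. So
$\pi(z)\leq2^{1-h}\abs{\Omega}$, as required.

\subsection*{The unit}
Proposition~\ref{real2} gives a unit $u$ such that $u^{dj}$ has the same partial
augmentations as
\begin{equation}\label{pa1}
w^{dj}+d\,w^{dj}(1-y^{j}).
\end{equation}
As a subgroup of a wreath product, $G$ acts on the set $\FF_{r}\times V$. If
$r\nmid j$, then $y^{j}$ is a nonzero element of $\FF_{r}V$ supported on fixed
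points of $w$. So $g=w^{dj}y^{j}$ has fewer fixed points on this set than $w^{dj}$,
and property (b) follows.

\section{The symmetric and alternating groups}\label{Sec:sym}

If $r=s$, keep $G_{1}$ and $\delta_{1}$ from the last section. If $r\neq s$, let
$G_{1}=\lara{y}\times\lara{y'}$ with $y$ of order $r$ and $y'$ of order $s$, and
let $\delta_{1}$ be induced from $([1]-[y])\otimes([1]-[y'])$. This is negligible:
at each prime $\ell$, the idempotent argument from the proof of
Lemma~\ref{exotic} applies to at least one of the two factors. Let $H$ and
$\sigma$ be as in Proposition~\ref{real2}, and fix distinct odd primes
$b_{1},b_{2}>18\abs{H}/\sigma$.

Every sufficiently large finite set can be made into an $H$-set
\[ \Omega=\Omega_{1}\sqcup\Omega',\qquad\Omega'=H\times\Omega_{0}, \]
where $\abs{\Omega_{0}}$ is a multiple of $2b_{1}b_{2}$, and $\Omega_{1}$ consists
of two copies of $H/\lara{w}$ and fewer than $2b_{1}b_{2}\abs{H}$ fixed points. Let
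$G$ be $\Sym(\Omega)$ or $\Alt(\Omega)$, and let $K=\Alt(\Omega)$. Then $H\leq K$.
Fixed spaces are denoted by superscripts.

\begin{lemma}\label{fix}
Let $\abs{\Omega}$ be large enough, and let $b\in\{b_{1},b_{2}\}$. Let
$x\in\Alt(\Omega')$ be an element of order $b$ without fixed points on $\Omega'$.
Then $\dim S^{x}\leq(18/b)\dim S$ for every simple module $S$, of any
characteristic, on which $K$ acts nontrivially.
\end{lemma}
\begin{proof}
A simple module for $\Alt(\Omega)$ is contained in a simple module for
$\Sym(\Omega)$ of at most twice its dimension. So it is enough to prove the bound
$(9/b)\dim S$ for $G=\Sym(\Omega)$.

Let $A$ be an abelian subgroup normalized by $x$ whose order is prime to the
characteristic. The weights of $A$ fixed by $x$ are those which are trivial on
$[A,x]$. So $S^{[A,x]}$ has a complement in $S$ which is free over $\lara{x}$, and
$S^{x}\cap S^{[A,x]}$ has codimension at most $(1/b)\dim S$ in $S^{x}$.

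We claim that $\Alt(\Omega')$ is generated by at most eight such groups $[A,x]$.
Let $\Xi$ be a transversal for the cycles of $x$ on $\Omega'$, and number its
points. Sorting the four-groups on $\{i,\dotsc,i+3\}$ by $i$ modulo $4$, we see that
$\Alt(\Xi)$ is generated by four abelian $2$-groups. Sorting the cycles
$(i,i+1,i+2)$ by $i$ modulo $3$, we see that it is also generated by three abelian
$3$-groups. Choose a family whose prime differs from the characteristic. For each
member $U$, let $A\cong U^{b}$ be the product of the conjugates of $U$ under
$\lara{x}$. Then $[A,x]$ contains $(\beta,\beta^{-1},1,\dotsc,1)$ and
$(\beta,1,\beta^{-1},1,\dotsc,1)$ for $\beta\in U$. So the group generated by the
$[A,x]$ projects onto $\Alt(\Xi)$ and contains a nontrivial commutator
$([\beta,\beta'],1,\dotsc,1)$. It therefore contains the simple group $\Alt(\Xi)$
and its conjugates under $\lara{x}$. Repeat this with a second transversal,
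obtained by replacing one point of $\Xi$ with its image under $x$. The alternating
groups on the translates of the two transversals generate $\Alt(\Omega')$, which
proves the claim.

Consequently $\dim S^{x}\leq(8/b)\dim S+\dim S^{\Alt(\Omega')}$. If the last term is
nonzero, $S$ is a quotient of the permutation module $M$ on the cosets of
$\Alt(\Omega')$. Being self-dual, $S$ is then also a submodule of $M$. So the last
term, which equals $\dim\Hom_{G}(M,S)$, is at most $\dim\Hom_{G}(M,M)$. This is the
number of double cosets of $\Alt(\Omega')$, and it is bounded in terms of
$\abs{\Omega_{1}}$, hence independently of $\abs{\Omega}$. On the other hand,
$\dim S$ tends to infinity with $\abs{\Omega}$, uniformly in $S$. Indeed, $K$ acts
faithfully and contains elementary abelian $2$-groups and $3$-groups of growing
rank, and those of at least one kind act by diagonalizable matrices. The lemma
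follows.
\end{proof}

Let $S$ be a simple module on which $K$ acts nontrivially, and choose
$b\in\{b_{1},b_{2}\}$ different from its characteristic. Let $\ZZ/b$ act freely on
$\Omega_{0}$. Then $A=(\ZZ/b)^{H}$ acts on $\Omega'=H\times\Omega_{0}$ by even
permutations, and is normalized by $H$. For $1\neq g\in H$, the group $[A,g]$
consists of the vectors whose entries add up to zero on each $\lara{g}$-orbit.
As $b\geq3$, it contains a vector $x$ without zero entries, and Lemma~\ref{fix}
applies to $x$. The weight spaces of $A$ stabilized by $g$ lie in $S^{x}$. Hence
the weight spaces with trivial stabilizer in $H$ add up to a free $kH$-summand of
codimension at most $(18\abs{H}/b)\dim S\leq\sigma\dim S$.

Proposition~\ref{real2} now gives a unit $u$. The partial augmentations of
$u^{dj}$ are those of (\ref{pa1}) if $r=s$, and those of
\[ w^{dj}+d\,w^{dj}(1-y^{j})(1-y'^{j}) \]
if $r\neq s$. Let $j$ be prime to $rs$. The group elements occurring in either
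expression all have the same order, and so the same cycle type on $\Omega'$. Their
cycle types on $\Omega_{1}$ are distinct. Thus property (b) holds with
$g=w^{dj}y^{j}$. This completes the proof of Theorem~\ref{ex}, and with it the
proofs of Corollary~\ref{CorPAP} and Theorem~\ref{MT}.

\end{document}
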